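# Exponential decay of correlations for almost every $C^1$ hyperbolic or non-uniformly expanding map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We take a $C^1$ map, with no condition on the modulus of continuity of its derivative, and compose it with a random smooth diffeomorphism drawn once and for all. We show that, almost surely, every mixing hyperbolic attractor of the resulting map carries a physical measure with full basin which is exponentially mixing of all orders. We prove the same for an open class of non-uniformly expanding maps. In particular, exponential mixing is prevalent among volume-preserving $C^1$ Anosov diffeomorphisms. The proof replaces bounded distortion by an induction on scales for a martingale of transition kernels.

## 1. Introduction

The statistical theory of chaotic maps rests on a distortion estimate: along two orbits which approach each other exponentially fast, Jacobians stay comparable forever. This holds when the derivative is Hölder, and then expanding maps and mixing hyperbolic attractors have a physical measure with exponential decay of correlations [Bow].

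With less regularity the known bounds deteriorate. Kloeckner [Kl] proved by optimal transportation that an expanding map whose Jacobian has modulus of continuity $|\log\epsilon|^{-\beta}$, with $\beta>1$, mixes at least like $t^{1-\beta}$. For maps that are only $C^1$ the theory breaks down. A volume-preserving expanding map need not be ergodic [Qu], and the foliations of an Anosov diffeomorphism need not be absolutely continuous [RY].

The goal of this article is to show that slow mixing is exceptional. We perturb an arbitrary $C^1$ map by a random *smooth* diffeomorphism. The perturbed map is as rough as the original one, and it is iterated deterministically. Nevertheless, exponential decay holds almost surely.

As in [Kl], we work with transition kernels and the Wasserstein metric. Our kernels are obtained by freezing the perturbation at large scales and resampling it at small scales. Distortion is subexponential for any $C^1$ map, which gives each kernel a subexponentially small spectral gap. The main point is that passing from one scale to the next changes the gap by an exponentially small amount, so that it never closes.

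### 1.1. Results for hyperbolic attractors

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d$, with normalized volume $m$. Given an integer $r\ge3$, Section 2.1 constructs a random $C^{r-1}$ diffeomorphism $\Phi$, as close to the identity as we wish, which preserves $m$ when $d\ge2$. Its law does not depend on the map to be perturbed.

We write $\|\cdot\|_{\rm Lip}$ for the sum of the uniform norm and the Lipschitz constant. A $T$-invariant probability $\mu$ is an *exponentially mixing physical measure* for a set $B\subset M$ if the following hold.

1. For $m$-almost every $x\in B$, we have $\frac1N\sum_{t<N}\delta_{T^tx}\to\mu$.
2. For each $k\ge 2$ there are $C,c>0$ such that, for all Lipschitz $\varphi_1,\dots,\varphi_k$ and all $0\le t_1\le\dots\le t_k$,
$$\Big|\int\prod_i\varphi_i\circ T^{t_i}\,d\mu-\prod_i\int\varphi_i\,d\mu\Big|\le Ce^{-c\min_i(t_{i+1}-t_i)}\prod_i\|\varphi_i\|_{\rm Lip}.$$
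3. Lipschitz observables satisfy the central limit theorem under $\mu$, possibly with zero variance.

**Theorem A.** *Let $T_0$ be any $C^1$ diffeomorphism of $M$ and let $T=\Phi\circ T_0$. Almost surely, every topologically mixing hyperbolic attractor of $T$ carries an exponentially mixing physical measure for its basin of attraction.*

A Borel subset of a Polish group is *Haar null* if some Borel probability vanishes on all its two-sided translates. Non-empty open sets are never Haar null.

**Corollary B.** *In the group of $m$-preserving $C^1$ diffeomorphisms, the Anosov diffeomorphisms for which $m$ is not exponentially mixing of all orders form a Haar null set.*

### 1.2. Results for non-uniformly expanding maps

Say that a $C^1$ local diffeomorphism $T$ *expands in the mean* if, for some $\tau>0$ and $p\ge1$,
$$\sup_{x\in M}\ \sum_{T^py=x}\frac{\|DT^p(y)^{-1}\|^\tau}{|\det DT^p(y)|}<1.\tag{1}$$
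Uniformly expanding maps satisfy (1). When $T$ preserves $m$, the condition says that the backward random walk contracts on average. For $d\ge2$ it allows neutral and contracting directions.

**Theorem C.** *There is a $C^1$-open set $\mathcal E$ of local diffeomorphisms, containing every topologically exact map which expands in the mean, with the following property. For every $C^1$ local diffeomorphism $T_0$, almost surely, if $T=\Phi\circ T_0$ lies in $\mathcal E$ then it has an exponentially mixing physical measure for $M$.*

Thus the maps with logarithmic modulus considered in [Kl] typically mix exponentially on Lipschitz observables, and this remains true for $\beta\le1$ and for every weaker modulus.

**Remark 1.1.** By [Qu], "almost surely" cannot be removed from Theorem C. We do not claim that $\mu$, or its conditional measures on unstable leaves, are absolutely continuous. Condition (1) excludes fixed points of Jacobian one, hence the Pomeau–Manneville maps.

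### 1.3. Short account of some previous works

Fan and Jiang [FJ] extended the theory of expanding maps to Dini derivatives, and [Kl] sharpened their rates. For normalized weights, Johansson and Öberg [JO] obtained uniqueness under square summability of variations. Boukhecham [Bou] constructed the physical measure of a $C^{1+\rm Dini}$ hyperbolic attractor; see also [DGT]. These works treat every map in their class, but they need a summability condition on the modulus.

Without such a condition, the positive results concern Baire-generic maps. Campbell and Quas [CQ] for expanding circle maps, and Qiu [Qi] for hyperbolic attractors, proved that there is generically a unique physical measure, with no rate of mixing. Generic $C^1$ maps have no absolutely continuous invariant probability [AB]. The measure-theoretic notion of typicality used here goes back to [Ch, HSY].

The closest work in method is that of Tang and Li [TL], who prove that ergodicity is generic among volume-preserving $C^1$ diffeomorphisms. They use independent local perturbations at many scales and compare an orbit with a Markov chain until its first close return. They also average out one scale by using the rarity of close encounters. These three ideas are all used below. What we add is an estimate in operator norm (Proposition 3.2) and an induction which preserves the spectral gap (Theorem 3.1). They give an exponential rate, and they apply to dissipative maps.

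### 1.4. Structure of the article

Section 2 defines the perturbation and the kernels, and isolates two properties of these kernels. Sections 3 and 4 use only these properties: the former proves a uniform spectral gap, and the latter transfers it to $T$. Sections 5 and 6 check the two properties in our two settings and finish the proofs.

## 2. General setting and preliminary results

The letters $C,c$ denote positive constants which may change from line to line. They never depend on the scale $n$ or on time.

### 2.1. The random perturbation

Cover $M$ by finitely many charts in which $m$ is Lebesgue measure. For each $n\ge n_1$, choose a finite family of coordinate cubes of side $2^{-n}$, called the cubes of *level* $n$. We require that the concentric cubes of half the side cover $M$, and that a ball of radius $2^{-n}$ meets boundedly many cubes of level $n$.

Choose smooth vector fields $Y_v$, linear in $v\in\mathbb R^d$, supported in $(-\frac12,\frac12)^d$ and equal to $v$ on $[-\frac38,\frac38]^d$. For $d\ge2$ we take them divergence free, with components $\frac1{d-1}\sum_j\partial_j\big(\chi\cdot(v_ix_j-v_jx_i)\big)$ for a cutoff $\chi$.

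Attach to the cubes independent random *coefficients* $\xi_Q\in[-1,1]^d$, with a common density which is Lipschitz on $\mathbb R^d$. If $Q$ has level $n$ and centre $x_Q$, let $\phi_Q$ be the time-one map of $2^{-rn}Y_{\xi_Q}(2^n(x-x_Q))$. Let $\Phi_n$ be the composition of the $\phi_Q$ of level $n$, in a fixed order.

For $k\le r$, the $C^k$ distance from $\Phi_n$ to the identity is $O(2^{(k-r)n})$. For large $n_1$, the limit
$$\Phi=\lim_{n\to\infty}\Phi_n\circ\dots\circ\Phi_{n_1}$$
therefore exists in $C^{r-1}$, uniformly in the coefficients, and is a diffeomorphism close to the identity.

Put $T=\Phi\circ T_0$ and $T_n=\Phi_n\circ\dots\circ\Phi_{n_1}\circ T_0$. Let $\mathcal F_n$ be generated by the coefficients of level at most $n$.

### 2.2. Transition kernels

Our main object is the kernel
$$P_n(x,\cdot)=\text{the law of }T(x)\text{ given }\mathcal F_n .$$
It satisfies $\mathbb E[P_{2n}\mid\mathcal F_n]=P_n$. At scale $n$, let $I(x)$ be the set of cubes of level greater than $n$ which meet the ball $B(T_nx,2^{-n})$. Put $R=r(d+1)+1$.

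**Lemma 2.1.** *For large $n$:*

(a) *$T(x)\in B(T_nx,2^{-n})$, and given $\mathcal F_n$, the point $T(x)$ depends only on the coefficients in $I(x)$;*

(b) *$P_n(x,\cdot)$ has a density of Lipschitz norm at most $2^{Rn}$.*

*Proof.* The levels above $n$ move a point by $O(2^{-rn})$ in total, which gives (a).

For (b), take a cube $Q$ of level $n+1$ whose concentric half contains $T_nx$, and fix all coefficients except $\xi_Q$. The maps applied before $\phi_Q$ leave the point well inside the region where $\phi_Q$ is the translation by $2^{-r(n+1)}\xi_Q$. Just after $\phi_Q$, its density therefore has Lipschitz norm $O(2^{r(d+1)n})$. The remaining composition and its inverse are bounded in $C^2$, so they preserve this bound. Now average over the other coefficients. ∎

A *word* at scale $n$ is a finite product of the kernels $P_n$ and $P_{2n}$. A *path* following a word is the corresponding inhomogeneous Markov chain. It can be generated by applying independent random maps, each of which is $T$ with its coefficients above level $n$, or above level $2n$, resampled.

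Put $\rho=2^{-n/2}$. By Lemma 2.1(a), for large $n$:
$$\text{if }I(x)\cap I(x')\ne\emptyset,\text{ then any successors of }x\text{ and }x'\text{ are at distance at most }\rho.\tag{2}$$

### 2.3. Admissible triples

Consider a triple $(\mathcal U,\Omega,m_0)$, where $\Omega\subset M$ is open and $\mathcal U$ is a $C^1$-open set of local diffeomorphisms mapping $\Omega$ into itself. The measure $m_0$ is a probability on $\Omega$ whose density is positive on $f(\Omega)$ for every $f\in\mathcal U$.

Let $E_n\in\mathcal F_n$ be the event that $T\in\mathcal U$ for all values of the coefficients above level $n$. These events increase to $\{T\in\mathcal U\}$.

**Definition 2.2.** The triple is *admissible* if there are $S\in\mathbb N$ and $\kappa\in(0,1]$ with the following property. Put
$$s=Sn,\qquad H=2^{\kappa n/50},\qquad\beta=2^{-\kappa n}.$$
Then for every $T_0$ and all large $n$, on $E_n$ and for all values of the finer coefficients:

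**(A1)** Every word $V$ of length $s$ satisfies $V(z,\cdot)\le H\,V(z',\cdot)+2^{-n}m$ for all $z,z'\in\Omega$.

**(A2)** Let $(X_j)$ be a path in $\Omega$ following a word, let $y\in M$ and let $0\le i<j$. If $j\ge s$, or if $X_0$ has law $m_0$, then
$$\mathbb P\big(\operatorname{dist}(X_j,y)\le\rho\big)\le\beta,\qquad\mathbb P\big(\operatorname{dist}(X_j,X_i)\le\rho\big)\le\beta .$$

### 2.4. Two elementary estimates

Kernels act on the right on signed measures on $\Omega$, which carry the total variation norm. We write $\|K\|=\sup_{x\in\Omega}\|\delta_xK\|$, and $|K|$ for the operator norm on measures of total mass zero. Thus $|K|\le\|K\|$, and $\|K\|=1$ for a transition kernel.

Expanding $(X+(Y-X))^k$ gives
$$\text{if }|X^k|\le Kq^k\text{ for all }k\ge0\text{ and }|Y-X|\le\zeta,\text{ then }|Y^k|\le K(q+K\zeta)^k.\tag{3}$$

Let $W$ be the Wasserstein distance of exponent one on $M^k$. If $\hat\nu$ is the empirical measure of $N$ independent samples of $\nu$, then
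$$\mathbb E\,W(\hat\nu,\nu)\le CN^{-1/(kd+2)}.\tag{4}$$
Indeed, a partition into $C\epsilon^{-kd}$ cells of diameter $\epsilon$ bounds the left side by $\epsilon+C\epsilon^{-kd/2}N^{-1/2}$.

## 3. The main contraction result

In this section and the next, an admissible triple is fixed.

**Theorem 3.1.** *Almost surely on $\{T\in\mathcal U\}$, there is $\theta\in(0,1)$ such that, for all large powers of two $n$ and all $t\ge0$,*
$$|P_n^t|\le2\,\theta^{\,t-32Sn}.$$

The key is that, in the middle of a long word, $P_{2n}$ and $P_n$ can be exchanged at an exponentially small cost. This is so although the two kernels are far apart in norm.

**Proposition 3.2.** *Let $U,V$ be words at scale $n$, of lengths $2s$ and $s$. For large $n$, on $E_n$,*
$$\mathbb E\big[\,\|U(P_{2n}-P_n)V\|\ \big|\ \mathcal F_n\big]\le2^{-\kappa n/9}.$$

*Proof.* We condition on $\mathcal F_n$ and let $\xi$ denote the remaining coefficients. Put $P=P_{2n}$, $\bar P=P_n$ and $\Delta=P-\bar P$. Write $U=U_0U_1$ with both factors of length $s$, and fix $x_0\in\Omega$.

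*Step 1: remove the supremum.* By (A1) applied to $U_0$,
$$\|U\Delta V\|\le H\int\|\delta_xU_1\Delta V\|\,U_0(x_0,dx)+2^{1-n}.$$

*Step 2: sample.* Let $N=\lceil2^{\kappa n/3}\rceil$. Given $\xi$, draw a path from $x_0$ following $U_0$. From its endpoint, draw $N$ independent paths following $U_1$, and call their endpoints $z_1,\dots,z_N$. By Jensen's inequality, the expectation of the integral in Step 1 is at most
$$\mathbb E\,\Big\|\frac1N\sum_i\delta_{z_i}\Delta V\Big\|.\tag{5}$$

*Step 3: the coefficients used at the $z_i$ are fresh.* Let $J=\bigcup_iI(z_i)$. Let $G$ be the event that:

- the sets $I(z_i)$ are pairwise disjoint, and
- $J$ is disjoint from $I(w)$ for every point $w$ from which one of the paths made a step.

This involves at most $3N^2s$ pairs of points. Prolong each of the $N$ paths by one step. By (2) and (A2), each pair violates the condition with probability at most $\beta$. We use the second inequality of (A2) when both points lie on the same one of the $N$ paths, and otherwise the first, after conditioning on the other paths. Hence $\mathbb P(G^c)\le3N^2s\beta$.

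Given $\xi$, the density of the paths is a product of transition densities, and the factor starting from $w$ depends only on $\xi_{I(w)}$. On $G$, this product does not involve $\xi_J$. Therefore, conditionally on paths in $G$, the coefficients $\xi_J$ keep their original product law and are independent of the other coefficients.

*Step 4: make $V$ independent of $\xi_J$.* Let $V'$ be the word $V$ computed with the coefficients in $J$ set to $0$. Paths following $V$ and $V'$ can be coupled until they reach a point $w$ with $I(w)\cap J\ne\emptyset$.

Prolong the $i$-th path by the word $PV$, or by $\bar PV$. By (2) and (A2), exactly as in Step 3, the part following $V$ makes a step from such a point with probability at most $Ns\beta$. Thus
$$\mathbb E\,\|\delta_{z_i}\Delta(V-V')\|\le4Ns\beta .$$

*Step 5: average.* Condition on paths in $G$ and on the coefficients outside $J$. Then $V'$ is fixed, and the signed measures $\delta_{z_i}\Delta V'$ are independent and centred.

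By (A1), both $\delta_{z_i}PV'$ and $\delta_{z_i}\bar PV'$ are bounded by the fixed measure $\omega=H\delta_{x_0}V'+2^{-n}m$, whose mass is at most $2H$. So $\delta_{z_i}\Delta V'$ has a density $g_i$ with respect to $\omega$, with $|g_i|\le1$. The conditional expectation of $\|\frac1N\sum_i\delta_{z_i}\Delta V'\|$ is then
$$\int\mathbb E\Big|\frac1N\sum_ig_i\Big|\,d\omega\le\frac{2H}{\sqrt N}.$$

Altogether, (5) is at most $2HN^{-1/2}+10N^2s\beta$. By Step 1, the expectation in the statement is $O(2^{-(1/6-1/25)\kappa n})$, which proves the claim. ∎

*Proof of Theorem 3.1.*

*Step 1: factorize.* Keep the notation $P,\bar P,\Delta$ at scale $n$, and put
$$\ell=8s,\qquad A=P^{2s}\bar P^{2s},\qquad B=\bar P^{2s}P^{2s},\qquad\zeta=2^{-\kappa n/20}.$$
We have
$$P^\ell-AB=\sum_{i<4s}P^{2s+i}\,\Delta\,\bar P^{4s-1-i}P^{2s},\qquad BA-\bar P^\ell=\sum_{i<4s}\bar P^{2s}P^i\,\Delta\,\bar P^{6s-1-i}.$$
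Each term contains a factor $U\Delta V$ as in Proposition 3.2, and its other factors have norm one. By Markov's inequality and the Borel–Cantelli lemma, almost surely on $\{T\in\mathcal U\}$, for all large $n$,
$$|P^\ell-AB|\le\zeta,\qquad|BA-\bar P^\ell|\le\zeta .$$

*Step 2: pass from $n$ to $2n$.* Suppose that $|\bar P^t|\le\bar K\bar\theta^t$ for all $t$, with $\bar\theta\le1\le\bar K$. Put $q=\bar\theta^\ell$. By (3), $|(BA)^k|\le\bar K(q+\bar K\zeta)^k$. Since $(AB)^k=A(BA)^{k-1}B$, it follows that
$$|(AB)^k|\le\bar Kq^{-1}(q+\bar K\zeta)^k .$$
Using (3) again, $|P^{\ell k}|\le\bar Kq^{-1}(q+2\bar K\zeta/q)^k$. Dividing an arbitrary time by $\ell$, we obtain
$$|P^t|\le K\theta^t\qquad\text{with}\qquad K=\bar K\,\bar\theta^{-2\ell},\quad\theta=\bar\theta\,(1+2K\zeta)^{1/\ell}.\tag{6}$$

*Step 3: start the induction.* Take a large power of two $n_0$, and let $H_0=2^{\kappa n_0/50}$. By (A1), the measures $\delta_zP_{n_0}^{Sn_0}$ have a common minorant of mass at least $1/(2H_0)$. Hence
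$$|P_{n_0}^t|\le2\theta_0^t,\qquad\text{where}\quad\theta_0^{Sn_0}=1-\frac1{2H_0}\ge\frac12 .$$

*Step 4: sum the losses.* Put $\nu_k=2^kn_0$. Starting from $K_0=2$ and $\theta_0$, let $K_k,\theta_k$ be the constants given by (6) at scale $\nu_k$. As long as the previous rates are at most one, we have $\theta_k\ge\theta_0$, and so $K_k\le2\theta_0^{-16S\nu_k}$. If $n_0\ge3200/\kappa$, this gives
$$K_{k+1}\le2\cdot2^{32\nu_k/n_0}\le2\cdot2^{\kappa\nu_k/100}.$$
Consequently, for large $n_0$,
$$\log\frac{\theta_{k+1}}{\theta_0}\le\frac1{2Sn_0}\sum_{i\le k}2^{-\kappa\nu_i/25}\le\frac{2^{-\kappa n_0/25}}{Sn_0}\le\frac1{4H_0Sn_0}\le\frac12|\log\theta_0|.$$
The induction therefore continues forever, with $\theta_k\le\theta_0^{1/2}$. The theorem follows with $\theta=\theta_0^{1/2}$. ∎

## 4. From the kernels to the map

**Theorem 4.1.** *Almost surely on $\{T\in\mathcal U\}$, the measures $T^t_*m_0$ converge to an exponentially mixing physical measure for $\Omega$.*

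*Proof.* For $\mathbf t=(t_1\le\dots\le t_k)$, let $\mathbb Q^{\mathbf t}$ be the law of $(T^{t_1}x,\dots,T^{t_k}x)$ when $x$ has law $m_0$. Let $\mathbb Q_n^{\mathbf t}$ be the corresponding law for the chain $P_n$ started from $m_0$. Constants may depend on $k$ and, after Step 1, on $T$.

*Step 1: compare orbits with paths.* We claim that almost surely on $\{T\in\mathcal U\}$, for all large $n$,
$$W(\mathbb Q^{\mathbf t},\mathbb Q_n^{\mathbf t})\le e^{-cn}\qquad\text{whenever }t_k\le n^3.\tag{7}$$

Condition on $\mathcal F_n$ and assume $E_n$. Draw $N=\lceil2^{\kappa n/3}\rceil$ independent points of law $m_0$. Compute the first $n^3$ steps of their $T$-orbits one step at a time, revealing the coefficients in $I(w)$ when a step is made from $w$. As long as $I(w)$ is disjoint from the sets revealed earlier, $T(w)$ has conditional law $P_n(w,\cdot)$.

The orbits can therefore be coupled with $N$ independent paths of $P_n$, so that they agree unless two such sets along these paths meet. By (2) and (A2), this has probability at most $(Nn^3)^2\beta$.

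Given $T$, the orbits provide $N$ independent samples of $\mathbb Q^{\mathbf t}$. The paths provide $N$ independent samples of $\mathbb Q_n^{\mathbf t}$. Applying (4) to both, we get
$$\mathbb E\big[W(\mathbb Q^{\mathbf t},\mathbb Q_n^{\mathbf t})\mid\mathcal F_n\big]\le CN^{-1/(kd+2)}+CN^2n^6\beta .$$
This is exponentially small in $n$, and there are only polynomially many $\mathbf t$. Markov's inequality and the Borel–Cantelli lemma give (7).

*Step 2: construct $\mu$.* From now on $n$ is a large power of two. By Theorem 3.1, $P_n$ has a unique stationary probability $\pi_n$ on $\Omega$. For $t\ge64Sn$, its chain is within $Ce^{-cn}$ of $\pi_n$ in total variation, whatever the starting point. With (7), this gives
$$W(T^t_*m_0,\pi_n)\le Ce^{-cn}\qquad\text{for }64Sn\le t\le n^3 .$$
The time intervals for $n$ and $2n$ overlap. Hence $\pi_n$ converges exponentially fast to some $\mu$, and
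$$W(T^t_*m_0,\mu)\le Ce^{-ct}.\tag{8}$$
In particular, $\mu$ is invariant.

*Step 3: split at the largest gap.* Let $g$ be the largest gap between consecutive entries of $\mathbf t$, and let $\mathbf t',\mathbf t''$ be the two blocks which it separates. We claim that
$$W\big(\mathbb Q^{\mathbf t},\mathbb Q^{\mathbf t'}\otimes\mathbb Q^{\mathbf t''}\big)\le Ce^{-cg}.\tag{9}$$
We may assume that $g$ is large. Choose $n$ with $64Sn\le g<128Sn$.

Suppose first that $t_1\le n^2$, so that $t_k\le n^3$. For the chain $P_n$, the two blocks are independent up to $Ce^{-cn}$ in total variation, by Theorem 3.1. Three applications of (7) give (9).

Suppose now that $t_1>n^2$. The three laws in (9) are images of $T^{t_1}_*m_0$ under maps with Lipschitz constant $e^{O(n)}$. By (8), translating all times so that $t_1=n^2$ changes these laws by $e^{O(n)-cn^2}$. This reduces the claim to the first case.

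*Step 4: conclude.* By (9) with $k=2$, the covariances of a Lipschitz observable under $m_0$ decay exponentially, uniformly in the initial time. Its Birkhoff averages thus have variance $O(1/N)$, and their means converge by (8). They converge $m_0$-almost everywhere along the squares, and hence along all integers. A countable dense family of observables gives property 1 on $T(\Omega)$, and therefore on $\Omega$.

Letting $t_1\to\infty$ with the gaps fixed shows that (9) also holds with $\mu$ in place of $m_0$. Property 2 follows by induction on $k$.

For property 3 we use the method of cumulants, as in [BG]. A joint cumulant vanishes when its variables split into two independent blocks. So (9) bounds the joint cumulant of $\varphi\circ T^{t_1},\dots,\varphi\circ T^{t_k}$ by $Ce^{-cg}$. The $k$-th cumulant of a Birkhoff sum of length $N$ is therefore $O(N)$. After centring and dividing by $\sqrt N$, the variance converges and the higher cumulants tend to zero. ∎

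## 5. Application to non-uniformly expanding maps

Let $T_*$ be topologically exact and satisfy (1). For a sequence of maps $f_1,f_2,\dots$, write $F_t=f_t\circ\dots\circ f_1$, and let
$$\mathscr L_t\varphi(x)=\sum_{F_ty=x}\frac{\varphi(y)}{|\det DF_t(y)|}$$
be its transfer operator.

**Lemma 5.1.** *There are $\vartheta\in(0,1)$ and $C_1$ with the following property. For every small $\eta>0$ there are $C$ and a neighbourhood $\mathcal U$ of $T_*$ such that, for all sequences in $\mathcal U$ and all Lipschitz $\varphi\ge0$:*

(a) *$\mathscr L_t\varphi\le Ce^{\eta t}\big(\int\varphi\,dm+\vartheta^t\|\varphi\|_{\rm Lip}\big)$;*

(b) *if $t$ is large, $\int\varphi\,dm=1$ and $\|\varphi\|_{\rm Lip}\le\vartheta^{-t/2}$, then $\mathscr L_t\varphi\ge C^{-1}e^{-C_1\eta t}$.*

*Proof.* Grouping the maps in blocks, we may assume that $p=1$ in (1); the leftover maps affect only the constants. Choose $q<1$ such that the sum in (1) is at most $q^2$ for all maps near $T_*$. Define $\gamma>0$ by $e^{\gamma\tau}=1/q$, and fix $\vartheta\in(\max(q,e^{-\gamma/2}),1)$.

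The *weight* of a backward orbit is the inverse of its Jacobian. Let $\sigma_j$ be the product of the norms $\|Df^{-1}\|$ over its first $j$ steps. The backward orbits of length $j$ from a given point which satisfy $\sigma_j\ge e^{-\gamma j}$ have total weight at most $e^{\gamma\tau j}q^{2j}=q^j$.

Call a backward orbit of length $l$ *contracting* if $\sigma_j\le e^{-\gamma j}$ for all $j\le l$; these are the hyperbolic times of [ABV]. Let $\mathscr K_l\varphi(y)$ be the contribution of the contracting orbits to $\mathscr L_l\varphi(y)$. Cutting each orbit at the last $j\ge0$ with $\sigma_j\ge e^{-\gamma j}$ gives
$$\mathscr L_t\varphi\le\sum_{j=0}^tq^j\sup\mathscr K_{t-j}\varphi.\tag{10}$$

Choose $\delta$ and $\mathcal U$ small, using only uniform continuity of the derivative. Then a contracting orbit from $y$ extends to an inverse branch on $B(y,\delta)$ which contracts by $e^{-\gamma l/2}$, and whose Jacobian stays within a factor $e^{\eta l}$ of its value at $y$. Distinct branches have disjoint images. Averaging over the ball, we get
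$$\mathscr K_l\varphi(y)\le Ce^{\eta l}\Big(\int\varphi\,dm+e^{-\gamma l/2}\|\varphi\|_{\rm Lip}\Big).\tag{11}$$
Together with (10), this proves (a). The same distortion bound, and (11) for the constant function, give on $B(y,\delta)$
$$\mathscr L_l\varphi\ge e^{-\eta l}\mathscr K_l\varphi(y)-Ce^{-\gamma l/2}\|\varphi\|_{\rm Lip}.\tag{12}$$

By exactness there is $j_0$ such that $T_*^{j_0}$ maps every ball of radius $\delta/2$ onto $M$. After shrinking $\mathcal U$, every composition of $j_0$ of its elements maps every ball of radius $\delta$ onto $M$.

For (b), apply (10) at time $t-j_0$, at a point where the left side is at least $1$. By (11), the terms with $j>2\eta t/|\log q|$ contribute at most $1/2$ when $t$ is large. So there are $y$ and $l=t-j_0-j$, with $j\le2\eta t/|\log q|$, such that $\mathscr K_l\varphi(y)\ge(1-q)/2$.

For small $\eta$, (12) now gives $\mathscr L_l\varphi\ge C^{-1}e^{-\eta t}$ on $B(y,\delta)$. The remaining $j_0+j$ maps send this ball onto $M$, and each has bounded Jacobian. This proves (b). ∎

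For a uniformly expanding map, every backward orbit is contracting in an adapted metric. Then (11) gives $\mathscr L_t1\le Ce^{\eta t}$ for every $\eta>0$, which justifies our claim that such maps satisfy (1).

*Proof of Theorem C.* We show that $(\mathcal U,M,m)$ is admissible for small $\eta$. Choose an even $S$ with $\vartheta^{-S/4}\ge2^{2R}$.

The first step of a word produces a density of Lipschitz norm at most $2^{2Rn}$, and the later steps apply independent maps from $\mathcal U$. By Lemma 5.1, the density of $V(z,\cdot)$ lies between $C^{-1}e^{-C_1\eta s}$ and $Ce^{\eta s}$ for every word $V$ of length $s$. This gives (A1), for any prescribed $\kappa$, once $\eta$ is small.

Similarly, $X_j$ has density at most $Ce^{\eta s}$ if $j\ge s/2$, or if $X_0$ has law $m$. So the first probability in (A2) is at most $Ce^{\eta s}\rho$. The same bound holds for the second when $j-i\ge s/2$, by conditioning on $X_i$. In the remaining case $X_i$ has density at most $Ce^{\eta s}$, and it suffices to estimate
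$$m\{x:\operatorname{dist}(F_lx,x)\le\rho\},\qquad1\le l\le s.\tag{13}$$

Let $L\ge2$ bound the Lipschitz constants of the maps near $T_*$. Choose $a>0$ with $L^{2a}\le2^{1/8}$, and then $b\in(0,\frac14)$ with $\vartheta^a\le2^{-(d+1)b}$. Put $\epsilon=2^{-bn}$.

If $l<an$, repeat the block $F_l$ a number $k$ of times such that $an\le kl<2an$. A point of the set in (13) satisfies $\operatorname{dist}(F_l^kx,x)\le kL^{kl}\rho\le\epsilon$. We may therefore assume $an\le l\le s$, at the cost of replacing $\rho$ by $\epsilon$.

Cover $M$ by $C\epsilon^{-d}$ balls $B$ of radius $\epsilon$. Apply Lemma 5.1(a) to a bump function above $1_B$. Since $\vartheta^l\le\epsilon^{d+1}$, we get $m(B\cap F_l^{-1}(2B))\le Ce^{\eta s}\epsilon^{2d}$. So (13) is at most $Ce^{\eta s}\epsilon$. Property (A2) follows with $\kappa=b/2$ when $\eta$ is small. Note that $S$ and $\kappa$ were chosen independently of $\eta$.

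Let $\mathcal E$ be the union of these neighbourhoods $\mathcal U$ over all $T_*$. The space of $C^1$ maps is separable and metrizable, so countably many of them cover $\mathcal E$. Theorem 4.1 applies to each. ∎

## 6. Application to hyperbolic attractors

### 6.1. Unstable discs

Let $\Lambda$ be a topologically mixing hyperbolic attractor of a $C^1$ diffeomorphism $T_*$. The case of a sink is trivial, so assume $E^u\ne0$. We use a smooth adapted metric, which changes distances only by a bounded factor. Fix $\lambda>1$ such that $DT_*$ expands $E^u$ by at least $\lambda^2$ and contracts $E^s$ by at least $\lambda^2$. Extend $E^u$ continuously near $\Lambda$.

Given $\eta>0$, we choose in this order:

- a narrow cone field around $E^u$;
- a small trapping neighbourhood $\Omega$ of $\Lambda$, which is a finite union of balls from a fixed countable basis;
- a small $\delta>0$;
- a large integer $j_0$;
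- a small neighbourhood $\mathcal U$ of $T_*$.

Constants $C$ may depend on these choices. We require every $f\in\mathcal U$ to map $\Omega$ into the set $\Omega^-$ of points at distance more than $5\delta$ from $M\setminus\Omega$. Let $m_0$ have a Lipschitz density which is positive exactly on $\Omega^-$.

A *plaque* is a $C^1$ submanifold of $\Omega$, of dimension $\dim E^u$, tangent to the cone field. A *disc* is a closed ball of radius $\delta$ for the inner distance of a plaque, such that the concentric ball of radius $2\delta$ is compact. Its normalized volume is denoted by $m_D$.

For a sequence in $\mathcal U$, keep the notation $F_j$, and put $J_j(y)=\prod_{i<j}|\det DT_*|_{E^u(F_iy)}|$. Say that $x$ *follows $y$ up to time $j$* if $\operatorname{dist}(F_ix,F_iy)\le4\delta$ for $j_0\le i\le j$. The choices above can be made so that the following standard facts hold for every sequence in $\mathcal U$.

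**(H1)** The maps preserve the cone field and expand its vectors by at least $\lambda$. A disc has volume between $C^{-1}$ and $C$, and meets any ball of radius $\epsilon$ in volume at most $C\epsilon$. On a disc, the inner distance is at most $\lambda^{1/2}$ times the ambient distance.

**(H2)** If $x$ lies in a plaque and follows $y$ up to time $j$, the Jacobian of $F_j$ along the plaque at $x$ is within a factor $Ce^{\eta j}$ of $J_j(y)$.

**(H3)** The points of a disc which follow $y$ up to time $j$ have volume at most $Ce^{\eta j}/J_j(y)$.

**(H4)** If $x$ follows $y$ up to time $2t$, then $\operatorname{dist}(F_tx,F_ty)\le C\lambda^{-t}$.

**(H5)** Given a disc and $y\in\Omega$, there is a point $y'$ within inner distance $\delta/2$ of the centre of the disc such that $\operatorname{dist}(F_iy',F_iy)\le\delta$ for all $i\ge j_0$.

None of these needs more than $C^1$ regularity; see [KH, Chapter 6] for the underlying graph transform. Facts (H1) and (H2) follow from uniform continuity of the derivative.

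For (H3), cut the image of the disc at time $j_0$ into boundedly many small graphs. By the cone condition, the relevant part of each is mapped injectively into a Lipschitz graph of bounded volume, and (H2) applies. For (H4), the difference between the two points at time $t$ either grows in the future or grows in the past.

For (H5), mixing and compactness provide $j_0$ with two properties. The set $T_*^{j_0}\Omega$ is very close to $\Lambda$, and the image under $T_*^{j_0}$ of the central half of any disc contains a disc centred very close to any prescribed point of $\Lambda$. Both persist in $\mathcal U$. Such a disc crosses the local stable manifold of $F_{j_0}y$ for the given sequence.

### 6.2. Two comparison lemmas

For $x$ in a plaque, let $D_j(x)$ be the ball of radius $\delta$ about $x$ for the metric pulled back by $F_j$. It has diameter at most $2\delta\lambda^{-j}$. When $x$ is far enough from the boundary of the plaque, $F_jD_j(x)$ is a disc. We then let $m_{j,x}$ be the probability on $D_j(x)$ which $F_j$ sends to the normalized volume of this disc.

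**Lemma 6.1.** *Let $\nu=\varphi m$ be a probability whose density is Lipschitz and vanishes outside $\Omega^-$. For each $j$ there are mixtures $\nu^\pm$ of the measures $m_{j,x}$, whose masses differ from $1$ by at most $C\lambda^{-j}\|\varphi\|_{\rm Lip}$, such that*
$$C^{-1}e^{-2\eta j}\,\nu^-\le\nu\le Ce^{2\eta j}\,\nu^+ .$$

*Proof.* Take a partition of unity subordinate to balls of radius $\delta/2$ centred in $\Omega^-$. Foliate the concentric balls of radius $5\delta$ by parallel flat plaques. This writes $\nu$ as an integral, against a finite measure on plaques, of measures $g\,d\mathrm{vol}$. Here $\|g\|_{\rm Lip}\le C\|\varphi\|_{\rm Lip}$, and $g$ is supported at distance at least $4\delta$ from the boundary of its plaque.

Let $g^+(x)$ and $g^-(x)$ be the supremum and infimum of $g$ on $D_j(x)$. On each plaque, form the measure $\int m_{j,x}\,g^\pm(x)\,d\mathrm{vol}(x)$, and let $\nu^\pm$ be its integral over the plaques. The claim on masses follows from the bound on the diameter of $D_j(x)$.

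The relation $y\in D_j(x)$ is symmetric. So the density of the above measure at $y$ is
$$\int_{D_j(y)}g^\pm(x)\,\frac{\operatorname{Jac}F_j(y)}{\mathrm{vol}(F_jD_j(x))}\,d\mathrm{vol}(x).$$
In this integral $g^-(x)\le g(y)\le g^+(x)$. By (H1) and (H2), the integral of the fraction alone lies between $C^{-1}e^{-2\eta j}$ and $Ce^{2\eta j}$. ∎

**Lemma 6.2.** *For any two discs $D,D'$, any $z\in M$, large $t$ and $\epsilon\ge C\lambda^{-t}$,*
$$m_D\big(F_t^{-1}B(z,\epsilon)\big)\le Ce^{4\eta t}\,m_{D'}\big(F_t^{-1}B(z,2\epsilon)\big).$$

*Proof.* Extend the sequence arbitrarily to time $2t$. In $D\cap F_t^{-1}B(z,\epsilon)$, choose a maximal set $Z$ of points no two of which follow each other up to time $2t$. By (H3), the left side is at most $Ce^{2\eta t}\sum_{y\in Z}1/J_{2t}(y)$.

For $y\in Z$, let $y'\in D'$ be given by (H5). The set $D_{2t}(y')$ lies in $D'$, and its points stay within $2\delta$ of the orbit of $y$ from time $j_0$ to time $2t$. These sets are therefore pairwise disjoint. By (H4) they lie in $F_t^{-1}B(z,2\epsilon)$. By (H1) and (H2), each has volume at least $C^{-1}e^{-2\eta t}/J_{2t}(y)$. Summing over $Z$ gives the claim. ∎

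### 6.3. Proofs of Theorem A and Corollary B

We show that $(\mathcal U,\Omega,m_0)$ is admissible with $\kappa=1/3$. Choose an even $S$ with $\lambda^{S/5}\ge2^{2R+3}$, and then $\eta$ with $e^{4\eta S}\le2^{1/300}$. This order is legitimate because $\lambda$ does not depend on $\eta$.

*Property (A1).* Let $V$ be a word of length $s$, and put $\epsilon=2^{-(2R+3)n}$. Condition on the maps used in its last $s-1$ steps. The first step, taken from $z$ or from $z'$, gives a density of Lipschitz norm at most $C2^{2Rn}$.

Apply Lemma 6.1 to both densities with $j=s/2$; the masses of the mixtures lie in $[\frac12,2]$. Then apply Lemma 6.2 to the remaining $s/2-1$ maps. After averaging over the maps, we get for every $y\in M$
$$V\big(z,B(y,\epsilon)\big)\le Ce^{4\eta s}\,V\big(z',B(y,2\epsilon)\big).$$
The densities $v_z,v_{z'}$ of these two laws are mixtures of one-step densities. By Lemma 2.1(b), they vary by at most $C2^{-3n}$ on these balls. Hence, for large $n$,
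$$v_z\le C2^{n/300}\big(v_{z'}+C2^{-3n}\big)+C2^{-3n}\le Hv_{z'}+2^{-n}.$$

*Property (A2).* Consider a set $D_j(x)$ and $0\le i<j$. By (H1), any two of its points satisfy
$$\operatorname{dist}(F_iw,F_iw')\le\lambda^{-1/2}\operatorname{dist}(F_jw,F_jw').$$
So the points $w$ with $\operatorname{dist}(F_jw,F_iw)\le\rho$ are mapped by $F_j$ to a set of diameter at most $C\rho$. They thus have $m_{j,x}$-measure at most $C\rho$. The same bound holds for the points with $\operatorname{dist}(F_jw,y)\le\rho$.

Suppose that $j\ge s$. Condition on the path up to time $j-s$, and apply Lemma 6.1 to the law of $X_{j-s+1}$ and the next $s-1$ maps. If $i\le j-s$, then $X_i$ is a fixed point $y$; otherwise the first bound of the previous paragraph applies. Both probabilities in (A2) are therefore at most $Ce^{2\eta s}\rho\le2^{-n/3}$. If $j<s$ and $X_0$ has law $m_0$, apply Lemma 6.1 directly to $m_0$.

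*Proof of Theorem A.* There are countably many possible sets $\Omega$. For each of them, countably many admissible triples have sets $\mathcal U$ with the same union as all admissible triples on $\Omega$. Almost surely, the conclusion of Theorem 4.1 holds for every selected triple with $T\in\mathcal U$.

Now let $\Lambda$ be a mixing hyperbolic attractor of $T$, other than a sink. We have just shown that $T$ belongs to an admissible triple whose set $\Omega$ is a trapping neighbourhood of $\Lambda$. It therefore belongs to a selected triple with the same $\Omega$. The resulting measure $\mu$ is supported on $\Lambda$. Since the basin of $\Lambda$ is $\bigcup_tT^{-t}\Omega$, almost every point of the basin equidistributes to $\mu$. ∎

*Proof of Corollary B.* A volume-preserving Anosov diffeomorphism is nonwandering, hence topologically mixing since $M$ is connected. If it has a physical measure with full basin, that measure is $m$, by dominated convergence.

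Let $\mathcal B$ be the exceptional set. It is Borel, because property 2 with given $k,C,c$ is a closed condition on $T$. It is also invariant under conjugation. For $g,h$ in the group, $\Phi\in g\mathcal Bh$ is therefore equivalent to $\Phi\circ(gh)^{-1}\in\mathcal B$. This event has probability zero by Theorem A, applied with $T_0=(gh)^{-1}$. ∎
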